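\documentclass[a4paper,twoside]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\restrict}{\mathop{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\graph}{graph}

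\begin{document}

\title{On the singular part of the first variation \\ of integral varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Outside a set of Hausdorff dimension at most $n-1$, the whole first variation
measure of an integral $n$ varifold in $\R^{n+1}$ is shown to be perpendicular
to the varifold. Outside such a set it is also local if $n=2$, but not if
$n\geq3$. In the latter case free boundary measures and perimeter measures need
not be rectifiable.
\end{abstract}

\section*{Introduction}

If the first variation of an integral varifold is a measure, it splits into the
mean curvature and a singular part, often called the generalised boundary. The
mean curvature behaves as in the smooth case: it is perpendicular, and it agrees
for two varifolds where they meet. Much less is known about the singular part,
which may be spread over sets of any dimension between $n-1$ and $n$. This paper
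decides, for hypersurfaces, which of the two properties persist on such sets.
Perpendicularity always does. Locality is governed by the dimension of harmonic
measure in $\R^n$, and so is the size of free boundaries and of boundaries of
sets of finite perimeter.

\paragraph{Basic definitions.} Throughout, $n\geq2$ and $U\subset\R^{n+1}$ is
open. A rectifiable $n$ varifold $\mu$ in $U$ is identified with its weight
measure. Its density is $\theta^n(\mu,x)$, and its approximate tangent plane
$T_x\mu$ is identified with the orthogonal projection onto it. The varifold is
integral if $\theta^n(\mu,x)$ is an integer for $\mu$ almost all $x$. It is of
locally bounded first variation if
\[
  (\delta\mu)(X)=\int T_x\mu\bullet DX(x)\ud\mu(x),
  \qquad X\in C^1_{\mathrm c}(U,\R^{n+1}),
\]
is given by a vector valued Radon measure, again denoted $\delta\mu$, with
variation measure $\|\delta\mu\|$. The part of $\delta\mu$ which is absolutely
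continuous with respect to $\mu$ is $-\vec H_\mu\,\mu$. Following Menne
\cite[5.1]{Men16}, the distributional boundary of a Borel set $E$ is
\[
  \partial_\mu E=(\delta\mu)\restrict E-\delta(\mu\restrict E),
\]
and $E$ has locally finite perimeter in $\mu$ if $\partial_\mu E$ is a Radon
measure.

For a Radon measure $\psi$ on $U$ let
\[
  R(\psi)=\big\{a\in U:\psi(B_r(a))=O(r^{n-1+\alpha})\text{ as $r\downarrow0$
  for some $\alpha>0$}\big\}.
\]
By the density theorems \cite[3.2]{Sim83}, the set $U\setminus R(\psi)$ has
Hausdorff dimension at most $n-1$, whereas $\psi\restrict R(\psi)$ vanishes on
all sets of dimension at most $n-1$. Hence a property holds $\psi$ almost
everywhere on $R(\psi)$ if and only if it holds $\psi$ almost everywhere outside
some set of dimension at most $n-1$.

\paragraph{Known results.} For integral varifolds of locally bounded first
variation, Brakke proved in \cite[5.8]{Bra78} that $\vec H_\mu(x)\perp T_x\mu$
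for $\mu$ almost all $x$. Locality states that the mean curvatures of two such
varifolds agree $\Ha^n$ almost everywhere on the set where both have positive
density. It was obtained under additional hypotheses by Sch\"atzle \cite{Sch09}
and by Leonardi and Masnou \cite{LM09}, and in general by Menne
\cite[4.8]{Men13}. Anisotropic versions are due to Kolasi\'nski and Santilli
\cite{KS26}. All of these results disregard a $\mu$ null set and therefore give
no information on the singular part.

The singular part has been studied in two settings. Firstly, a varifold in the
closure of a smooth domain has free boundary if its first variation along fields
tangent to the boundary is given by a $\mu$ integrable function. Its singular
first variation is then carried by the boundary of the domain. De Masi asked in
\cite[Section 1.1]{DM21} whether this boundary measure is $(n-1)$ rectifiable.
Assuming density at least one and mean curvature in $L^p$ with $p>1$, he proved
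that its restriction to the points of positive lower and finite upper $n-1$
density is rectifiable, see \cite[Theorem 1.2]{DM21}. Secondly, Menne showed in
\cite{Men16} that $\partial_\mu E$ is rectifiable for almost every superlevel set
$E$ of a weakly differentiable function. He noted that, for the rectifiable
varifolds admitted there, this may fail for other sets. A theory of functions of
bounded variation on varifolds is proposed by Menne and Scharrer in \cite{MS22}.

\paragraph{Problem.} Is the free boundary measure of an integral varifold
rectifiable? Does De Giorgi's structure theorem hold for sets of finite
perimeter in an integral varifold with $\|\delta\mu\|\ll\mu$? Behind both
questions lies a more basic one. Half planes show that perpendicularity and
locality can fail on a set of dimension $n-1$. Do they hold for the whole
measure $\delta\mu$ outside such a set?

\paragraph{Results of the present paper.} For perpendicularity the answer is
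positive in every dimension.

\begin{citing}[Theorem \ref{thm:perp}]
Suppose $\mu$ is an integral $n$ varifold in $U$ of locally bounded first
variation and $\delta\mu=\eta\|\delta\mu\|$.

Then, for $\|\delta\mu\|$ almost all $a\in R(\|\delta\mu\|)$, the plane $T_a\mu$
exists and $\eta(a)\perp T_a\mu$.
\end{citing}

Since $\mu$ almost every point belongs to $R(\|\delta\mu\|)$, this contains
Brakke's theorem for hypersurfaces. Locality extends in dimension two.

\begin{citing}[Theorem \ref{thm:local}]
Suppose $n=2$, $\mu_1$ and $\mu_2$ are integral $2$ varifolds in $U$ of locally
bounded first variation, $\psi=\|\delta\mu_1\|+\|\delta\mu_2\|$, and
$\delta\mu_l=\eta_l\psi$.

Then $\theta^2(\mu_2,a)\,\eta_1(a)=\theta^2(\mu_1,a)\,\eta_2(a)$ for $\psi$
almost all $a\in R(\psi)$.
\end{citing}

Consequently, for $n=2$ the measures in the first two questions are carried by
sets of dimension at most $1$, see Corollary \ref{cor:boundaries}. In all higher
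dimensions locality fails and both questions have a negative answer.

\begin{citing}[Theorem \ref{thm:example}]
Suppose $n\geq3$.

Then there exist $0<\alpha<1$, a function $u\geq0$ of class $C^{1,\alpha}$ on
$\R^n$, and a nonzero Radon measure $\sigma$ on $\R^n\times\{0\}$ vanishing on
all sets of dimension less than $n-1+\alpha$, such that the varifolds
$\mu_\pm=\Ha^n\restrict\graph(\pm u)$ satisfy
\[
  \delta\mu_\pm=-\vec H_\pm\,\mu_\pm\mp e_{n+1}\sigma,
  \qquad \vec H_\pm\in L^1(\mu_\pm),\qquad \sigma\perp\mu_\pm.
\]
In particular, $\mu_+$ has free boundary in $\{x_{n+1}\geq0\}$ with boundary
measure $\sigma$. Moreover, $\mu=\mu_++\mu_-$ has density $1$ almost everywhere,
$\|\delta\mu\|\ll\mu$, and $\partial_\mu\{x_{n+1}>0\}=e_{n+1}\sigma$.
\end{citing}

Three points are not decided here: whether the first two theorems hold in higher
codimension, whether their exceptional sets can be chosen rectifiable, and
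whether the mean curvature in the example can be better than integrable.

\paragraph{Method of proof.} Near a suitable compact subset $K$ of $R(\psi)$, the
varifolds are replaced by finitely many Lipschitzian graphs using Menne's
approximation \cite{Men10}. Test fields localised to the $r$ neighbourhood of
$K$ have derivative of order $1/r$, so all errors in that neighbourhood have to
be $o(r)$. For the error caused by the first variation this holds because the
approximation is phrased in terms of isoperimetric ratios. The error caused by
the tilt is handled by a mean square estimate for the oscillation of the tangent
plane, applied at a scale much smaller than $r$.

Perpendicularity then follows from a commutator estimate of the kind used by
Constantin, E and Titi \cite{CET94}. For locality, the difference of the
averaged graphs vanishes on the projection of $K$ and solves a linear equation.
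This allows the defect of locality to be compared with harmonic measure, which
has dimension at most $1$ in the plane by Jones and Wolff \cite{JW88}. The
example is a regularised Green function of one of Wolff's snowflake domains
\cite{Wol95}.

\paragraph{Organisation of the paper.} The tangent plane is estimated in Section
\ref{sec:tilt} and the graphs are constructed in Section \ref{sec:approx}.
Sections \ref{sec:perp} and \ref{sec:local} contain the positive results.
Section \ref{sec:example} contains the example and uses only \ref{mini:graph}
from the earlier sections.

\paragraph{Additional notation.} $B_r(a)$ is a closed ball, $K_r$ is the closed
$r$ neighbourhood of a set $K$, and $\omega_n=\Le^n(B_1(0))$. Moreover,
$\pi(x)=(x_1,\dots,x_n)$, $T=\R^n\times\{0\}$, $\ell(r)=\log^4(1/r)$, and
\[
  C(a,r,h)=\{x:|\pi(x-a)|\leq r,\ |x_{n+1}-a_{n+1}|\leq h\}.
\]
In any dimension, $\varphi_\varrho$ is a standard radial mollifier which is
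positive exactly in the interior of $B_\varrho(0)$. If $d$ is the distance from
a compact set, $\zeta_r$ denotes a smooth function with values in $[0,1]$ such
that $\zeta_r=1$ on $\{d\leq r/2\}$, $\spt\zeta_r\subset\{d\leq r\}$, and
$|\nabla\zeta_r|\leq\Gamma/r$. The positive, finite numbers $c$ and $\Gamma$ may
change from line to line. They may depend on the varifolds and on the compact
set under consideration, but not on points or radii.

\section{Oscillation of the tangent plane}\label{sec:tilt}

The main estimate of this section is Lemma \ref{lem:osc}. It yields tangent
planes almost everywhere with respect to the first variation, and it will be
used again in Section \ref{sec:approx}.

\begin{miniremark}\label{mini:facts}
Three known facts will be used. Suppose $\mu$ is a rectifiable $n$ varifold in
$U$ of locally bounded first variation and $B_r(a)\subset U$.
\begin{enumerate}
\item\label{fact:mono} If $0<s<r$, the monotonicity identity \cite[5.1]{All72}
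gives
\[
  s^{-n}\mu(B_s(a))\leq r^{-n}\mu(B_r(a))
  +\int_s^r t^{-n}\|\delta\mu\|(B_t(a))\ud t.
\]
In particular, $\theta^n(\mu,\cdot)$ exists and is finite on $R(\|\delta\mu\|)$.
\item\label{fact:lower} There is $\varepsilon_n>0$ such that, if $\mu$ is
integral, $a\in\spt\mu$, and
$\|\delta\mu\|(B_s(a))\leq\varepsilon_n\,\mu(B_s(a))^{1-1/n}$ for $0<s<r$, then
$\mu(B_r(a))\geq(\varepsilon_nr/n)^n$. See \cite[2.5]{Men09}.
\item\label{fact:planes} A stationary integral varifold in $\R^{n+1}$ whose
tangent plane almost everywhere equals $P$ is a locally finite sum of planes
parallel to $P$ with integer multiplicities. See \cite[2.1]{Men10}.
\end{enumerate}
\end{miniremark}

\begin{lemma}\label{lem:twopoint}
Suppose $\nu$ is a rectifiable $n$ varifold in $\R^{n+1}$ with compact support
and bounded first variation, and $\varrho>0$.

Then, with $\Gamma$ depending only on $n$,
\[
  \varrho^{-n-1}\iint_{|x-z|\leq\varrho}|T_x\nu-T_z\nu|^2\ud\nu(x)\ud\nu(z)
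  \leq\Gamma\iint\frac{\ud\nu(z)\ud\|\delta\nu\|(x)}{(\varrho+|x-z|)^n}.
\]
\end{lemma}

\begin{proof}
Let $T_x^\perp=I-T_x\nu$, $g=\varphi_\varrho*\nu$, and
$N=\varphi_\varrho*(T^\perp\nu)$. Let $u$ be the Newtonian potential with
$\Delta u=g$, so that $\int|D^2u|^2=\int g^2$. Expanding
$\int|N-D^2u|^2\geq0$ gives
\[
  \int(g^2-|N|^2)\leq2\int(gI-N)\bullet D^2u
  =2(\delta\nu)\big(\nabla(\varphi_\varrho*u)\big).
\]
Since $T_x^\perp$ has rank one,
$1-T_x^\perp\bullet T_z^\perp=\frac12|T_x\nu-T_z\nu|^2$. Thus the left hand side
equals
\[
  \tfrac12\iint(\varphi_\varrho*\varphi_\varrho)(x-z)\,|T_x\nu-T_z\nu|^2
  \ud\nu(x)\ud\nu(z),
\]
and $\varphi_\varrho*\varphi_\varrho\geq c\varrho^{-n-1}$ on $B_\varrho(0)$.
Finally, $\nabla(\varphi_\varrho*u)$ is the convolution of $\nu$ with a kernel
bounded by $\Gamma(\varrho+|\cdot|)^{-n}$.
\end{proof}

\begin{remark}
The computation is a form of the positivity of $n|M|^2-(\operatorname{trace}M)^2$
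on divergence free matrix fields which is familiar from compensated compactness,
see Tartar \cite{Tar85}. Codimension one is essential here.
\end{remark}

\begin{lemma}\label{lem:osc}
Suppose $\mu$ is a rectifiable $n$ varifold in $U$ of locally bounded first
variation, $K$ is compact, $K_{r_0}\subset U$, $0<\alpha\leq1$, and
$\|\delta\mu\|(B_r(b))\leq r^{n-1+\alpha}$ whenever $b\in K$ and $0<r\leq r_0$.

Then, for small $s$ and $s^{1+\alpha/n}\leq\varrho\leq s$,
\[
  \int_{K_s}\int_{K_s\cap B_\varrho(x)}|T_x\mu-T_z\mu|^2\ud\mu(z)\ud\mu(x)
  \leq\Gamma\varrho^{n+1}\ell(\varrho).
\]
\end{lemma}

\begin{proof}
Multiply $\mu$ by a cut off function equal to $1$ near $K$. Thereafter $\mu$ has
compact support, $U=\R^{n+1}$, the measure $\psi=\|\delta\mu\|$ is finite, and
$\psi(B_r(b))\leq Mr^{n-1+\alpha}$ for some $M$ and all $b\in K$, $r>0$. Let
$l=\log(1/\varrho)$. For each of the at most $\Gamma l$ numbers
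$t=2^j\varrho\leq1$, $j\geq0$, define
\[
  Z(t)=\{z:\psi(B_t(z))>4^nMt^{n-1}\}.
\]
If $\dist(z,K_s)\leq2t$, then
$\psi(B_t(z))\leq M(s+3t)^{n-1+\alpha}\leq4^nMt^{n-1}$, because
$s^{n-1+\alpha}\leq\varrho^{n-1}$. Hence $\dist(Z(t),K_s)\geq2t$.

Choose smooth functions $\chi_t$ with values in $[0,1]$ and
$|\nabla\chi_t|\leq\Gamma/t$ which vanish on $Z(t)$ and equal $1$ outside its
$t$ neighbourhood. Let $\chi=\prod_t\chi_t$, so that $\chi=1$ on $K_s$. If
$\chi(x)>0$, then $\psi(B_t(x))\leq\Gamma t^{n-1}$ for all $t\geq\varrho$.
Therefore \ref{mini:facts}\,\eqref{fact:mono} implies
\begin{equation}\label{eq:mass}
  \mu(\{\chi>0\}\cap B_t(z))\leq\Gamma l\,t^n
  \quad\text{for $z\in\R^{n+1}$, $t\geq\varrho$}.
\end{equation}
A maximal disjoint family of balls $B_t(z)$ with $z\in Z(t)$ has at most
$\Gamma t^{1-n}$ members, and the concentric balls of radius $3t$ cover
$\spt\nabla\chi_t$. Since $\nabla\chi=0$ where $\chi=0$, \eqref{eq:mass} yields
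$\int|\nabla\chi|\ud\mu\leq\Gamma l^2$. Consequently $\nu=\chi\mu$ satisfies
$\|\delta\nu\|(\R^{n+1})\leq\Gamma l^2$. Summing \eqref{eq:mass} over dyadic
radii also gives $\int(\varrho+|x-z|)^{-n}\ud\nu(z)\leq\Gamma l^2$ for all $x$.
Now apply Lemma \ref{lem:twopoint}.
\end{proof}

\begin{lemma}\label{lem:zero}
Suppose $\mu$ is an integral $n$ varifold in $U$ of locally bounded first
variation and $\psi=\|\delta\mu\|$.

Then $\theta^n(\mu,a)>0$ for $\psi$ almost all $a\in R(\psi)$.
\end{lemma}

\begin{proof}
Write $\delta\mu=\eta\psi$. Almost every $a$ is a Lebesgue point of $\eta$ with
respect to $\psi$, and satisfies $0<\psi(B_{3r}(a))\leq3^{n+2}\psi(B_r(a))$ for
arbitrarily small $r$. Indeed, failure of the latter condition forces
$\psi(B_r(a))=O(r^{n+2})$, which happens only on a $\psi$ null set. For small
radii of this kind, testing $\delta\mu$ with $\eta(a)$ times a cut off function
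gives
\[
  \psi(B_{3r}(a))\leq\Gamma r^{-1}\mu(B_{2r}(a)).
\]

Suppose in addition that $a\in R(\psi)$ and $\theta^n(\mu,a)=0$. For small $r$,
\ref{mini:facts}\,\eqref{fact:lower} shows that each
$x\in B_{2r}(a)\cap\spt\mu$ is the centre of a ball $B$ of radius less than $r$
with $\mu(B)\leq\Gamma\psi(B)^{n/(n-1)}$. Besicovitch's covering theorem then
gives
\[
  \mu(B_{2r}(a))\leq\Gamma\psi(B_{3r}(a))^{n/(n-1)}=o(r)\,\psi(B_{3r}(a)),
\]
contradicting the preceding inequality.
\end{proof}

\begin{lemma}\label{lem:tangent}
Suppose $\mu_1$ and $\mu_2$ are integral $n$ varifolds in $U$ of locally bounded
first variation, $\mu=\mu_1+\mu_2$, and $\psi=\|\delta\mu_1\|+\|\delta\mu_2\|$.

Then, for $\psi$ almost all $a\in R(\psi)$ with $\theta^n(\mu,a)>0$, the plane
$T_a\mu$ exists and there is $\alpha>0$ with
\[
  \int_{B_r(a)}|T_x\mu-T_a\mu|^2\ud\mu(x)\leq r^{n+\alpha}\quad\text{for small $r$}.
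\]
Moreover, $\theta^n(\mu_l,a)$ is an integer and the rescalings of $\mu_l$ at $a$
converge to $\theta^n(\mu_l,a)\Ha^n\restrict T_a\mu$ for $l=1,2$.
\end{lemma}

\begin{proof}
It suffices to consider $a$ in a compact set $K$ such that
$\psi(B_r(b))\leq r^{n-1+\gamma}$ for $b\in K$ and $r\leq r_0$, where
$0<\gamma\leq1$. Let
\[
  h(a,r)=r^{-2n}\int_{B_r(a)}\int_{B_r(a)}|T_x\mu-T_z\mu|^2\ud\mu(x)\ud\mu(z).
\]
Fubini's theorem and Lemma \ref{lem:osc} with $s=\varrho=2r$ give
$\int_Kh(a,r)\ud\psi(a)\leq\Gamma r^\gamma\ell(r)$. Hence
$\sum_j2^{j\gamma/2}h(a,2^{-j})<\infty$ for $\psi$ almost all $a\in K$, the sum
being taken over large $j$. Fix such a point with $\theta^n(\mu,a)>0$. There are
planes $P_j$ with
\[
  \int_{B_{2^{-j}}(a)}|T_x\mu-P_j|^2\ud\mu(x)=O(2^{-j(n+\gamma/2)}).
\]
Thus $|P_{j+1}-P_j|=O(2^{-j\gamma/4})$, and the limit $P$ satisfies the asserted
estimate with $\alpha=\gamma/3$.

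By Allard's compactness theorem \cite[6.4]{All72}, the rescalings of $\mu_l$ at
$a$ subconverge to stationary integral varifolds. Each limit has tangent plane
$P$ almost everywhere and constant density ratio $\theta^n(\mu_l,a)$ about $0$.
By \ref{mini:facts}\,\eqref{fact:planes} it equals
$\theta^n(\mu_l,a)\Ha^n\restrict P$, and the multiplicity is an integer.
\end{proof}

\section{Approximation by graphs near a compact set}\label{sec:approx}

In this section the varifolds are replaced by graphs over a fixed plane. The
result is Lemma \ref{lem:graphs}, which reduces both positive theorems to
statements about Lipschitzian functions on $\R^n$. Its starting point is the
following case of Menne's approximation lemma.

\begin{lemma}[Menne \protect{\cite[2.18]{Men10}}]\label{lem:menne}
Suppose $Q$ is a positive integer.

Then there exist $\varepsilon_0>0$ and $\Gamma_0<\infty$, depending only on $n$
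and $Q$, with the following property.

Let $0<\varepsilon\leq\varepsilon_0$, and let $\mu$ be an integral $n$ varifold
in $U$ of locally bounded first variation with
\begin{equation}\label{eq:hyp}
\begin{gathered}
  B_{4r}(a)\subset U,\qquad\mu(B_{4r}(a))\leq(Q+1)\omega_n(4r)^n,\\
  |\mu(C(a,r,r))-Q\omega_nr^n|\leq\tfrac12\omega_nr^n,\\
  \mu\big(C(a,r,2r)\setminus C(a,r,r/2)\big)\leq\tfrac12\omega_nr^n.
\end{gathered}
\end{equation}
Call a ball $B$ \emph{bad} if
\[
  \|\delta\mu\|(B)>\varepsilon\,\mu(B)^{1-1/n}\qquad\text{or}\qquad
  \int_B|T_x\mu-T|\ud\mu(x)>\varepsilon\,\mu(B).
\]
Let $Z$ consist of the points of $C(a,r,r)$ which have positive upper $n$ density
and are the centre of a bad ball of radius less than $2r$, and let
$G=C(a,r,r)\setminus Z$. Let $Y$ be the set of $y\in B_r(\pi a)$ such that the
densities of $\mu$ at the points of $G\cap\pi^{-1}\{y\}$ are nonnegative integers
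with sum $Q$. Then:
\begin{enumerate}
\item\label{menne:sum} For almost all $y\in B_r(\pi a)$ these densities are
nonnegative integers with sum at most $Q$.
\item\label{menne:graph} $Y$ is measurable, and there are $f_1,\dots,f_Q:Y\to\R$
with $\Lip f_i\leq1$ such that, for $y\in Y$, the number of $i$ with $f_i(y)=t$
is $\theta^n(\mu,(y,t))$ if $(y,t)\in G$ and $0$ otherwise.
\item\label{menne:est} $\Le^n(B_r(\pi a)\setminus Y)
+\mu\big(C(a,r,r)\setminus(G\cap\pi^{-1}Y)\big)\leq\Gamma_0\,\mu(Z)$.
\end{enumerate}
\end{lemma}

\begin{remark}
In the notation of \cite{Men10} one takes $L=1$, $h=r$,
$\delta_1=\delta_2=\delta_3=1/2$, and $\delta_4=1/4$. The $f_i$ are the values
of the $Q$ valued function in increasing order. The description of $Y$ and
\eqref{menne:sum} are contained in the proof of the first two conclusions there.
\end{remark}

\begin{miniremark}\label{mini:graph}
For $\xi\in\R^n$ let $F(\xi)=(1+|\xi|^2)^{1/2}$ and
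$A(\xi)=\nabla F(\xi)=\xi/F(\xi)$. For $X\in C^1_{\mathrm c}(\R^n,\R^{n+1})$ write
\[
  S(\xi)\bullet DX=F(\xi)\sum_{k=1}^n\partial_kX_k
  +A(\xi)\bullet\Big(\nabla X_{n+1}-\sum_{k=1}^n\xi_k\nabla X_k\Big).
\]
If $f:\R^n\to\R$ is Lipschitzian, the area formula shows that the first
variation of $\Ha^n\restrict\graph f$ along any field which agrees with
$X\circ\pi$ on the graph is $\int S(\nabla f)\bullet DX\ud\Le^n$.
\end{miniremark}

\begin{lemma}\label{lem:graphs}
Suppose $\mu_1$, $\mu_2$, $\mu$, and $\psi$ are as in Lemma \ref{lem:tangent},
and $E\subset R(\psi)$ is a Borel set with $\psi(E)>0$ on which
$\theta^n(\mu_1,\cdot)$ and $\theta^n(\mu_2,\cdot)$ are positive.

Then, after a rotation, there exist a compact set $K\subset E$ with $\psi(K)>0$,
numbers $0<\alpha\leq1$ and $r_1>0$, index sets $I_1=\{1,\dots,Q_1\}$ and
$I_2=\{Q_1+1,\dots,Q_1+Q_2\}$, and functions $f_i:\R^n\to\R$ with $\Lip f_i\leq1$
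for $i\in I_1\cup I_2$, such that the following four statements hold with
\[
  L=\pi(K),\qquad d=\dist(\cdot,L),\qquad\beta=\alpha/(4n).
\]
\begin{enumerate}
\item\label{g:touch} $K\subset\graph f_i$ for all $i$, and
$\theta^n(\mu_l,\cdot)=Q_l$ on $K$. For $b\in K$, the plane $T_b\mu$ is the graph
of a linear function, whose gradient is denoted $q(\pi b)$.
\item\label{g:decay} The function $q:L\to\R^n$ is H\"older continuous with
exponent $\alpha/2$, and
\[
  \fint_{B_r(y)}|\nabla f_i-q(y)|^2\ud\Le^n\leq\Gamma r^\alpha
  \quad\text{for $y\in L$, $r>0$}.
\]
\item\label{g:osc} For all $i$ and $j$, small $r$, and
$r^{1+\beta}\leq\varrho\leq r$,
\[
  \int_{\{d\leq r\}}\fint_{B_\varrho(y)}|\nabla f_i(y)-\nabla f_j(z)|^2
  \ud z\ud y\leq\Gamma\varrho\,\ell(r).
\]
\item\label{g:var} There is a finite Borel measure $\lambda$ on $\R^n$ with
$\lambda(L)=0$ such that
\[
  \bigg|\sum_{i\in I_l}\int S(\nabla f_i)\bullet DX\ud\Le^n
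  -\int_K(X\circ\pi)\bullet\mathrm d(\delta\mu_l)\bigg|
  \leq\int(|X|+d\,|DX|)\ud\lambda
\]
for $l=1,2$ and all $X\in C^1(\R^n,\R^{n+1})$ with $\spt X\subset\{d\leq r_1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Construction]
By Lemma \ref{lem:tangent}, after passing to a subset of $E$ of positive
measure, $\theta^n(\mu_l,\cdot)$ equals a positive integer $Q_l$. Fix
$\varepsilon\leq\varepsilon_n$ admissible in Lemma \ref{lem:menne} for $Q_1$ and
$Q_2$. Take it so small that $Q_l\Ha^n\restrict P$ satisfies \eqref{eq:hyp} at
$a=0$ with strict inequalities whenever $|P-T|\leq\varepsilon$.

Rotating and passing to further subsets, one finds $\alpha$, $r_0$, and a compact
set $K$ with $\psi(K)>0$ such that, for $b\in K$ and $0<r\leq4r_0$, the varifold
$\mu_l$ satisfies \eqref{eq:hyp} with $Q_l$ and $b$, and
\begin{equation}\label{eq:uniform}
\begin{gathered}
  |T_b\mu-T|\leq\varepsilon/4,\qquad\mu_l(B_r(b))\geq\tfrac12\omega_nr^n,\\
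  \psi(B_r(b))\leq r^{n-1+\alpha},\qquad
  \int_{B_r(b)}|T_x\mu-T_b\mu|^2\ud\mu(x)\leq r^{n+\alpha}.
\end{gathered}
\end{equation}
If $|x-b|\leq3\varrho/4$, then
$B_{\varrho/4}(b)\subset B_\varrho(x)\subset B_{2\varrho}(b)$. Hence, after
decreasing $r_0$,
\begin{equation}\label{eq:notbad}
  \text{no ball $B_\varrho(x)$ with $\dist(x,K)\leq3\varrho/4$ and
  $\varrho<2r_0$ is bad for $\mu_l$}.
\end{equation}
Finally, shrink $K$ so that $K\subset B_{r_0/4}(a)$ for some $a\in K$.

Applying Lemma \ref{lem:menne} to $\mu_l$ in $C=C(a,r_0,r_0)$ gives $Z_l$, $G_l$,
$Y_l$, and functions $f_i$ for $i\in I_l$. Extend these to $\R^n$ with
$\Lip f_i\leq1$, and let
\begin{gather*}
  \nu_l=\sum_{i\in I_l}\Ha^n\restrict\graph f_i,\\
  e=\sum_{l=1}^2\Big(\mu_l\restrict\big(C\setminus(G_l\cap\pi^{-1}Y_l)\big)
  +\nu_l\restrict\pi^{-1}(\R^n\setminus Y_l)\Big).
\end{gather*}
By \ref{lem:menne}\,\eqref{menne:graph},
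$\mu_l\restrict(G_l\cap\pi^{-1}Y_l)=\nu_l\restrict\pi^{-1}Y_l$. Therefore
\begin{equation}\label{eq:compare}
  |(\delta\mu_l)(W)-(\delta\nu_l)(W)|\leq\Gamma\int|DW|\ud e
\end{equation}
for all fields $W$ of class $C^1$ with support in $C$.
\end{proof}

\begin{proof}[Proof of \eqref{g:touch} and \eqref{g:decay}]
Let $b\in K$ and let $r$ be small. Apply Lemma \ref{lem:menne} again, now in
$C(b,r,r)$. By \eqref{eq:notbad}, the new set $Z$ equals $Z_l\cap C(b,r,r)$.
Hence, by \ref{lem:menne}\,\eqref{menne:sum}, almost every point of the new set
$Y$ lies in $Y_l$, and over such a point all graphs with index in $I_l$ lie in
$C(b,r,r)$. Thus \ref{lem:menne}\,\eqref{menne:est} yields
\begin{equation}\label{eq:localerror}
  e(B_r(b))+\sum_l\Le^n(B_r(\pi b)\setminus Y_l)
  \leq\Gamma\sum_l\mu_l(Z_l\cap B_{2r}(b)).
\end{equation}

Let $Z_l'$ consist of the points of $Z_l$ which are the centre of a ball $B$ of
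radius less than $2r_0$ with
$\|\delta\mu_l\|(B)>\varepsilon\mu_l(B)^{1-1/n}$. Let
$D=\{x:|T_x\mu-T|>\varepsilon/2\}$, and let $J$ be either $\{b\}$ or $K$. By
\eqref{eq:notbad}, each bad ball of radius less than $2r_0$ with centre in $J_r$
lies in a ball of radius $3r$ with centre in $J$. If it satisfies the first
alternative, then \eqref{eq:uniform} gives
\[
  \mu_l(B)\leq\Gamma\psi(B)^{n/(n-1)}\leq\Gamma r^{1+\alpha/n}\psi(B).
\]
If it satisfies the second, then $\mu_l(B)\leq\Gamma\mu_l(D\cap B)$.
Besicovitch's covering theorem therefore implies
\begin{equation}\label{eq:bad}
\begin{aligned}
  \mu_l(Z_l'\cap J_r)&\leq\Gamma r^{1+\alpha/n}\psi(J_{3r}),\\
  \mu_l\big((Z_l\setminus Z_l')\cap J_r\big)&\leq\Gamma\mu_l(D\cap J_{3r}).
\end{aligned}
\end{equation}

Since $|T_x\mu-T_b\mu|\geq\varepsilon/4$ for $x\in D$, \eqref{eq:uniform} and
\eqref{eq:bad} with $J=\{b\}$ bound the right hand side of \eqref{eq:localerror}
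by $\Gamma r^{n+\alpha}$. In particular, the new set $Y$ has positive measure.
Hence $\graph f_i$ meets $C(b,r,r)$ for all small $r$, and \eqref{g:touch}
follows.

For $i\in I_l$ and almost all $y\in Y_l\cap B_r(\pi b)$, the point $x=(y,f_i(y))$
lies in $B_{2r}(b)$, and
$|\nabla f_i(y)-q(\pi b)|\leq\Gamma|T_x\mu-T_b\mu|$. Together with
\eqref{eq:uniform} and \eqref{eq:localerror}, this gives the estimate in
\eqref{g:decay} for small $r$. For the remaining $r$ it is trivial. Applying it
at $y,y'\in L$ with $r=|y-y'|$ gives the H\"older continuity of $q$.
\end{proof}

\begin{proof}[Proof of \eqref{g:osc}]
It will first be shown that, for small $r$,
\begin{equation}\label{eq:error}
  e(K_r)+\sum_l\Le^n(\{d\leq r\}\setminus Y_l)\leq\Gamma r^{1+\beta}\ell(r).
\end{equation}
Let $t=r^{1+\beta}$, so that $t^n=r^{n+\alpha/4}$. For $\mu_l$ almost all
$x\in(D\cap K_r)\setminus Z_l'$ one has $\mu(B_t(x))\geq ct^n$ by
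\ref{mini:facts}\,\eqref{fact:lower}. Using \eqref{eq:uniform} at some
$b\in K\cap B_r(x)$, one obtains
\[
  \int_{B_t(x)}|T_x\mu-T_z\mu|^2\ud\mu(z)
  \geq\tfrac12(\varepsilon/4)^2\mu(B_t(x))-(2r)^{n+\alpha}\geq ct^n.
\]
Lemma \ref{lem:osc} with $s=2r$ now gives
$\mu_l((D\cap K_r)\setminus Z_l')\leq\Gamma t\,\ell(r)$. Hence \eqref{eq:bad} with
$J=K$ gives $\mu_l(Z_l\cap K_r)\leq\Gamma r^{1+\beta}\ell(r)$. Summing
\eqref{eq:localerror}, with $2r$ in place of $r$, over a maximal $r$ separated
subset of $K$ yields \eqref{eq:error}.

Next, the sheets will be shown to be close to each other. The function
$g=f_i-f_j$ vanishes at each $y\in L$, and
$\fint_{B_r(y)}|\nabla g|\leq\Gamma r^{\alpha/2}$ by \eqref{g:decay}.
Poincar\'e's inequality, summed over dyadic radii, gives
$\fint_{B_r(y)}|g|\leq\Gamma r^{1+\alpha/2}$. Since $\Lip g\leq2$,
\[
  \sup_{B_r(y)}|g|^{n+1}\leq\Gamma\int_{B_{2r}(y)}|g|\ud\Le^n
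  \leq\Gamma r^{n+1+\alpha/2}.
\]
As $\beta\leq\alpha/(2n+2)$, this shows $|f_i-f_j|\leq\Gamma r^{1+\beta}$ on
$\{d\leq r\}$.

Now let $i\in I_l$, $j\in I_{l'}$, $d(y)\leq r$, and $|y-z|\leq\varrho$. The
points $(y,f_i(y))$ and $(z,f_j(z))$ lie in $K_{3r}$, and their distance is at
most $\Gamma\varrho$. The part of the integral in \eqref{g:osc} where $y\in Y_l$
and $z\in Y_{l'}$ is therefore at most $\Gamma\varrho\,\ell(r)$, by Lemma
\ref{lem:osc} applied with $\Gamma r$ and $\Gamma\varrho$. The remaining part is
at most $\Gamma r^{1+\beta}\ell(r)$ by \eqref{eq:error}.
\end{proof}

\begin{proof}[Proof of \eqref{g:var}]
Let $r_1=r_0/20$ and $h(x)=|x_{n+1}-f_1(\pi x)|$, and regard $d$ as a function of
$x$ by means of $\pi$. Let $V=\{x:0<d\leq r_1,\ h\leq3d\}$. On $V$ there holds
$d\leq\dist(\cdot,K)\leq5d$. By \eqref{eq:error}, $e(K)=0$ and
$1/\dist(\cdot,K)$ is locally $e$ integrable. Hence
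\[
  \lambda=\Gamma\,\pi_\#\big((\psi+d^{-1}e)\restrict V\big)
\]
is a finite measure with $\lambda(L)=0$.

For small $t>0$ choose a smooth function $\chi_t$ with values in $[0,1]$ which
equals $1$ where $h\leq2d+t$, vanishes where $h\geq3(d+t)$, and satisfies
$|\nabla\chi_t|\leq\Gamma/(d+t)$. Then $|\nabla\chi_t|\leq\Gamma/\dist(\cdot,K)$,
and $\chi_t=1$ near all the graphs because $|f_i-f_1|\leq2d$. Apply
\eqref{eq:compare} to $W=\chi_t\,X\circ\pi$. By \ref{mini:graph},
$(\delta\nu_l)(W)$ is the sum occurring in \eqref{g:var}. Moreover, $W=X\circ\pi$
on $K$, and each point outside $K\cup V$ lies outside $\spt W$ for small $t$. The
assertion follows by dominated convergence as $t\downarrow0$.
\end{proof}

\section{Perpendicularity}\label{sec:perp}

In this section the first variation is tested with fields tangent to a
mollification of the averaged graph. The mollification takes place at the scale
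$r^{1+\beta}$ and the cut off at the scale $r$, so that terms quadratic in the
oscillation of the gradients disappear in the limit.

\begin{theorem}\label{thm:perp}
Suppose $\mu$ is an integral $n$ varifold in $U$ of locally bounded first
variation and $\delta\mu=\eta\|\delta\mu\|$.

Then, for $\|\delta\mu\|$ almost all $a\in R(\|\delta\mu\|)$, the plane $T_a\mu$
exists and $\eta(a)\perp T_a\mu$.
\end{theorem}

\begin{proof}
Existence follows from Lemmas \ref{lem:zero} and \ref{lem:tangent}. If
perpendicularity failed on a set $E$ of positive measure, Lemma \ref{lem:graphs}
could be applied to $E$ with $\mu_1=\mu_2$ equal to the given varifold. It
therefore suffices to prove, in the notation of that lemma, that
\begin{equation}\label{eq:goal}
  \int_K\big(\phi_0(e_k+q_ke_{n+1})\big)\circ\pi\bullet\mathrm d(\delta\mu)=0
\end{equation}
for $\phi_0\in C^\infty(\R^n)$ and $k=1,\dots,n$. Indeed, $\pi|K$ is injective,
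and the vectors $e_k+q_ke_{n+1}$ span the tangent plane.

Write $Q=Q_1$, let all sums run over $i\in I_1$, and allow $\Gamma$ to depend on
$\phi_0$. For small $r$ define $\varrho=r^{1+\beta}$ and
\begin{gather*}
  f=Q^{-1}\sum f_i,\qquad v_i=f_i-\varphi_\varrho*f,\qquad
  p=\varphi_\varrho*\nabla f,\\
  \tau(y)^2=\sum\fint_{B_\varrho(y)}|\nabla f_i-p(y)|^2\ud\Le^n.
\end{gather*}
By \ref{lem:graphs}\,\eqref{g:osc} and Jensen's inequality,
\begin{equation}\label{eq:small}
  \int_{\{d\leq r\}}\Big(\tau^2+\sum|\nabla v_i|^2\Big)\ud\Le^n
  \leq\Gamma\varrho\,\ell(r)=o(r).
\end{equation}
If $d(y)\leq2r$ and $y_0\in L$ is nearest to $y$, then
\ref{lem:graphs}\,\eqref{g:decay} gives
\[
  \fint_{B_{2\varrho}(y)}|\nabla f_i-q(y_0)|^2\ud\Le^n
  \leq\Gamma r^{\alpha-n\beta}\leq\Gamma r^{2\beta}.
\]
Hence $p\to q$ uniformly on $L$ as $r\downarrow0$, and for $d(y)\leq2r$
\begin{equation}\label{eq:sup}
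  \tau(y)+\varrho|Dp(y)|+\fint_{B_\varrho(y)}|\nabla f-p|\ud\Le^n
  \leq\Gamma r^\beta=\Gamma\varrho/r.
\end{equation}

Let $\phi=\zeta_r\phi_0$ and $X=\phi(e_k+p_ke_{n+1})$. Then $|X|+r|DX|\leq\Gamma$
and $\spt X\subset\{d\leq r\}$. Since $\lambda(\{d\leq r\})\to0$,
\ref{lem:graphs}\,\eqref{g:var} shows that the left hand side of \eqref{eq:goal}
is the limit of $\sum\int S(\nabla f_i)\bullet DX$.

Using $\nabla p_k=\partial_kp$, one computes
\[
  S(\xi)\bullet DX=F(\xi)\partial_k\phi-(\xi_k-p_k)A(\xi)\bullet\nabla\phi
  +\phi\,A(\xi)\bullet\partial_kp.
\]
Insert $\xi=\nabla f_i=p+\nabla v_i$ and expand about $p$. As $DA$ is symmetric,
the result is
\[
  \partial_k(\phi F(p))+\nabla v_i\bullet\partial_k(\phi A(p))
  -\partial_kv_i\,A(p)\bullet\nabla\phi+O(r^{-1}|\nabla v_i|^2),
\]
where the remainder vanishes outside $\{d\leq r\}$. The first term has integral
$0$. After two integrations by parts, the integral of the second term equals that
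of $\partial_kv_i\Div(\phi A(p))$. In view of \eqref{eq:small}, it follows that
\begin{equation}\label{eq:expanded}
  \sum\int S(\nabla f_i)\bullet DX=Q\int h\Div A(p)+o(1),
  \qquad h=\phi\,(\partial_kf-p_k).
\end{equation}

To estimate the last integral, let $b=Q^{-1}\sum A(\nabla f_i)$. Insert the
expansion
\[
  b(z)=A(p(y))+DA(p(y))(\nabla f(z)-p(y))
  +O\Big(\sum|\nabla f_i(z)-p(y)|^2\Big)
\]
into $\Div(\varphi_\varrho*b)(y)=\int\nabla\varphi_\varrho(y-z)\bullet b(z)\ud z$.
The constant term contributes $0$, and the linear term contributes
$(\Div A(p))(y)$. Thus \eqref{eq:sup} yields
\[
  |\Div A(p)-\Div(\varphi_\varrho*b)|\leq\Gamma\tau^2/\varrho\leq\Gamma\tau/r
  \quad\text{on $\{d\leq r\}$}.
\]
Since $\int|h|\tau=o(r)$ by \eqref{eq:small},
\[
  \int h\Div A(p)=-\int b\bullet\nabla(\varphi_\varrho*h)+o(1).
\]
By \eqref{eq:sup}, the function $\varphi_\varrho*h$ is bounded by $\Gamma r^\beta$
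and its gradient by $\Gamma/r$. Its support lies in $\{d\leq2r\}$. Applying
\ref{lem:graphs}\,\eqref{g:var} to $(\varphi_\varrho*h)e_{n+1}$ gives
\[
  \Big|\int b\bullet\nabla(\varphi_\varrho*h)\Big|
  \leq\Gamma r^\beta+\Gamma\lambda(\{d\leq2r\})=o(1).
\]
Hence \eqref{eq:expanded} tends to $0$, and \eqref{eq:goal} is proved.
\end{proof}

\begin{remark}
A half plane shows that the dimension $n-1$ of the exceptional set is optimal.
Integrality cannot be weakened to a lower bound on the density: the first
variation of $(1+g(x_1))\Ha^n\restrict T$, where $g$ is the Cantor function, is
tangential and vanishes on all sets of dimension at most $n-1$.
\end{remark}

\section{Locality in dimension two}\label{sec:local}

The result from potential theory needed here is the theorem of Jones and Wolff
\cite{JW88}: \emph{the harmonic measure of any bounded domain in $\R^2$ is
carried by a set of Hausdorff dimension at most $1$.} It will first be put in a
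form which tolerates the error in \ref{lem:graphs}\,\eqref{g:var}.

\begin{lemma}\label{lem:planar}
Suppose $O\subset\R^2$ is open, $L\subset O$ is compact, $d=\dist(\cdot,L)$,
$w:O\to\R$ is Lipschitzian with $w=0$ on $L$, $\sigma$ is a finite signed measure
on $L$ vanishing on all Borel sets of dimension at most $1$, $\lambda$ is a finite
measure with $\lambda(L)=0$, and
\[
  \Big|\int\nabla w\bullet\nabla\vartheta\ud\Le^2-\int\vartheta\ud\sigma\Big|
  \leq\int(|\vartheta|+d\,|\nabla\vartheta|)\ud\lambda
  \quad\text{for $\vartheta\in C^1_{\mathrm c}(O)$}.
\]

Then $\sigma=0$.
\end{lemma}

\begin{proof}
Choose $\chi\in C^\infty_{\mathrm c}(O)$ equal to $1$ near $L$. Choose an open
disc $D$ containing $\spt\chi$ so large that $\dist(\cdot,\partial D)>d+1$ on
$\spt\chi$, and let $\Omega=D\setminus L$. By \cite{JW88}, some Borel set $N$ of
dimension at most $1$ carries the harmonic measures of all components of
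$\Omega$. Since $|\sigma|(N)=0$, it suffices to show $\sigma(J)=0$ for every
compact $J\subset L\setminus N$.

Choose $g_j\in C^\infty_{\mathrm c}(D)$ with values in $[0,1]$ converging
pointwise to the characteristic function of $J$. Let
$v_j\in g_j+W^{1,2}_0(\Omega)$ be harmonic in $\Omega$ and equal to $g_j$ on $L$.
In $\Omega$, the function $v_j$ is the integral of $g_j$ against harmonic measure.
Hence $0\leq v_j\leq1$, and $v_j\to0$ and $\nabla v_j\to0$ locally uniformly in
$\Omega$. By Kellogg's theorem, $v_j$ is continuous at each point of $L$ outside a
polar set, and polar sets have dimension $0$. For these classical facts see
\cite[Chapters 2 and 9]{HKM93}.

The interior gradient estimate for harmonic functions gives
$d\,|\nabla(\varphi_t*v_j)|\leq\Gamma$ on $\spt\chi$, uniformly in $j$ and small
$t$. One may therefore insert $\vartheta=\chi\,\varphi_t*v_j$ and let
$t\downarrow0$ to see that the hypothesis holds for $\vartheta=\chi v_j$. Its
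right hand side tends to $0$ as $j\to\infty$ by dominated convergence. Moreover,
\[
  \int\nabla w\bullet\nabla(\chi v_j)=\int\nabla(\chi w)\bullet\nabla v_j
  +\int(v_j\nabla w-w\nabla v_j)\bullet\nabla\chi.
\]
The first summand vanishes because $\chi w\in W^{1,2}_0(\Omega)$. The second
tends to $0$ because $\spt\nabla\chi$ is a compact subset of $\Omega$. Thus
$\sigma(J)=\lim_j\int g_j\ud\sigma=0$.
\end{proof}

\begin{theorem}\label{thm:local}
Suppose $n=2$, $\mu_1$ and $\mu_2$ are integral $2$ varifolds in $U$ of locally
bounded first variation, $\psi=\|\delta\mu_1\|+\|\delta\mu_2\|$, and
$\delta\mu_l=\eta_l\psi$.

Then $\theta^2(\mu_2,a)\,\eta_1(a)=\theta^2(\mu_1,a)\,\eta_2(a)$ for $\psi$
almost all $a\in R(\psi)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:zero}, both sides vanish almost everywhere on the part of
$R(\psi)$ where one of the densities is $0$. Suppose the equation fails on a set
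$E\subset R(\psi)$ of positive measure on which both densities are positive, and
apply Lemma \ref{lem:graphs}. By Theorem \ref{thm:perp}, the nonzero vector
$\eta_1/Q_1-\eta_2/Q_2$ is normal to the common tangent plane almost everywhere
on $K$, so its third component does not vanish. Hence
\[
  \sigma=\pi_\#\Big(\big((\eta_1/Q_1-\eta_2/Q_2)\bullet e_3\big)\,
  \psi\restrict K\Big)
\]
is a nonzero signed measure on $L$. As $\pi|K$ is bi Lipschitzian, $\sigma$
vanishes on all sets of dimension at most $1$. Define
\[
  w=\frac1{Q_1}\sum_{i\in I_1}f_i-\frac1{Q_2}\sum_{j\in I_2}f_j,\qquad
  b=\frac1{Q_1}\sum_{i\in I_1}A(\nabla f_i)
  -\frac1{Q_2}\sum_{j\in I_2}A(\nabla f_j).
\]
Then $w=0$ on $L$. Below, $\vartheta$ ranges over $C^1_{\mathrm c}(\{d<r_1\})$.
The letter $\lambda$ denotes a finite measure with $\lambda(L)=0$ which may change
from line to line but does not depend on $\vartheta$. By
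\ref{lem:graphs}\,\eqref{g:var},
\begin{equation}\label{eq:nonlinear}
  \Big|\int b\bullet\nabla\vartheta-\int\vartheta\ud\sigma\Big|
  \leq\int(|\vartheta|+d\,|\nabla\vartheta|)\ud\lambda.
\end{equation}
This will be reduced to Lemma \ref{lem:planar} in three steps.

\emph{Firstly, the equation is linearised.} Let $\tilde d$ be a regularised
distance: it is smooth outside $L$, with $cd\leq\tilde d\leq d$ and
$|\nabla\tilde d|\leq\Gamma$. Define $p=q$ on $L$ and
$p(y)=(\varphi_{\tilde d(y)}*\nabla f_1)(y)$ for $y\notin L$. For $y\notin L$ and
every $\xi\in\R^2$,
\begin{equation}\label{eq:p}
  |p(y)-\xi|+d(y)|Dp(y)|\leq\Gamma\fint_{B_{d(y)}(y)}|\nabla f_1-\xi|\ud\Le^2.
\end{equation}
If $\xi$ is the value of $q$ at a point of $L$ nearest to $y$, the right hand side
is at most $\Gamma d(y)^{\alpha/2}$ by \ref{lem:graphs}\,\eqref{g:decay}.
Consequently $p$ is H\"older continuous on $\R^2$. Let
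\[
  s=\max_{i,j}|\nabla f_i-\nabla f_j|,\qquad\kappa=|\nabla f_1-p|+d\,|Dp|.
\]
Use \ref{lem:graphs}\,\eqref{g:osc} with $\varrho=r^{1+\beta}$ to estimate $s$.
Use it with $\varrho=r$, together with \eqref{eq:p} for $\xi=\nabla f_1(y)$, to
estimate $\kappa$. This gives
\begin{equation}\label{eq:skappa}
  \int_{\{d\leq r\}}s^2\leq\Gamma r^{1+\beta}\ell(r),\qquad
  \int_{\{r/2<d\leq r\}}\kappa^2\leq\Gamma r\,\ell(r).
\end{equation}
In particular $s=0$ almost everywhere on $L$. Summation over dyadic $r$ shows
\begin{equation}\label{eq:summable}
  \int_{\{0<d<r_1\}}s\,(s+\kappa)\,d^{-1}\ud\Le^2<\infty.
\end{equation}
The field $b$ is the mean of the differences $A(\nabla f_i)-A(\nabla f_j)$ over
$I_1\times I_2$. Hence $|b-DA(p)\nabla w|\leq\Gamma s(s+\kappa)$, and by
\eqref{eq:summable} one may replace $b$ by $DA(p)\nabla w$ in
\eqref{eq:nonlinear}.

\emph{Secondly, the determinant is normalised.} The eigenvalues of $DA(\xi)$ are
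$F(\xi)^{-1}$ and $F(\xi)^{-3}$, so $M=F(p)^2DA(p)$ has determinant $1$. To insert
$F(p)^2\vartheta$ as a test function, approximate $p$ by the smooth maps
\[
  p_t=(1-\zeta_t)p+\zeta_t\,\varphi_t*\nabla f_1.
\]
They are uniformly bounded, agree with $p$ on $\{d>t\}$, and converge pointwise
to $p$. By \eqref{eq:p},
\[
  t\,|Dp_t(y)|\leq\Gamma\fint_{B_t(y)}|\nabla f_1-\nabla f_1(y)|\ud\Le^2
  \quad\text{for almost all $y\in\{d\leq t\}$}.
\]
Therefore $d\,|Dp_t|\leq\Gamma$. Moreover, \ref{lem:graphs}\,\eqref{g:osc} and
\eqref{eq:skappa} imply
\[
  \int_{\{d\leq t\}}s\,|Dp_t|\ud\Le^2\leq\Gamma t^{\beta/2}\ell(t)\to0.
\]
Now test with $F(p_t)^2\vartheta$. Since $|\nabla w|\leq s$, the term in which the
derivative falls on $F(p_t)^2$ is bounded by
\[
  \Gamma\int_{\{d>0\}}|\vartheta|\,s\,\kappa\,d^{-1}\ud\Le^2+o(1).
\]
Letting $t\downarrow0$ and using \eqref{eq:summable}, one obtains
\begin{equation}\label{eq:linear}
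  \Big|\int M\nabla w\bullet\nabla\vartheta-\int\vartheta F(p)^2\ud\sigma\Big|
  \leq\int(|\vartheta|+d\,|\nabla\vartheta|)\ud\lambda.
\end{equation}

\emph{Thirdly, the coordinates are changed.} The metric $M^{-1}$ is H\"older
continuous. By the theorem of Korn and Lichtenstein, see \cite{Che55}, some
neighbourhood of a point of $\spt\sigma$ carries isothermal coordinates of class
$C^1$, which may be taken bi Lipschitzian. Choose a compact subset $L'$ of $L$ in
this neighbourhood with $\sigma\restrict L'\neq0$. Then \eqref{eq:linear} remains
valid with $L$ and $\sigma$ replaced by $L'$ and $\sigma\restrict L'$, because the
distance increases and the rest of $\sigma$ can be absorbed into $\lambda$. Since
$\det M=1$, the first integral in \eqref{eq:linear} becomes the Dirichlet form in
the new coordinates. Lemma \ref{lem:planar} now gives $\sigma\restrict L'=0$, a
contradiction.
\end{proof}

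\begin{corollary}\label{cor:boundaries}
Suppose $n=2$ and $\mu$ is an integral $2$ varifold in $U$ of locally bounded
first variation.

Then the following two statements hold:
\begin{enumerate}
\item If $\|\delta\mu\|\ll\mu$ and $E$ has locally finite perimeter in $\mu$, then
$\partial_\mu E$ is carried by a set of dimension at most $1$.
\item If $\Sigma$ is a properly embedded surface of class $C^2$ in $U$, then the
part of $\|\delta\mu\|\restrict\Sigma$ which is singular with respect to $\mu$ is
carried by a set of dimension at most $1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first statement take $\mu_1=\mu\restrict E$ and $\mu_2=\mu$. By Lemma
\ref{lem:zero}, $\theta^2(\mu,\cdot)>0$ holds $\psi$ almost everywhere on
$R(\psi)$. Hence $\delta\mu_1=\theta^2(\mu_1,\cdot)\theta^2(\mu,\cdot)^{-1}
\delta\mu$ on $R(\psi)$. The quotient equals the characteristic function of $E$ at
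$\mu$ almost all points, so $\partial_\mu E$ vanishes on $R(\psi)$.

For the second statement take $\mu_1=\mu$ and $\mu_2=\Ha^2\restrict\Sigma$. This
gives $\delta\mu=-\vec H_\Sigma\,\mu$ on $\Sigma\cap R(\psi)$.
\end{proof}

\section{An example in dimensions three and higher}\label{sec:example}

The theorem of Jones and Wolff has no analogue in $\R^3$. In this section that
failure is transferred to varifolds.

\begin{miniremark}\label{mini:wolff}
Wolff constructed in \cite{Wol95} a bounded domain $\Omega\subset\R^3$ whose
harmonic measure $\omega$, with some pole $z\in\Omega$, is not carried by any set
of dimension at most $2$; see also \cite{LVV05}. By Bourgain \cite{Bou87},
$\omega$ is carried by an $\Le^3$ null set. Let $N(y)=(4\pi|y|)^{-1}$. The Green
function $G=N(\cdot-z)-N*\omega$ is nonnegative on $\R^3$. It vanishes at all
regular boundary points, hence $\omega$ almost everywhere. By the density theorems
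there are therefore $0<\alpha<1$ and a compact set $J\subset\partial\Omega$ with
\[
  \omega(J)>0,\qquad\Le^3(J)=0,\qquad G|J=0,
\]
and $\omega(B_r(y))\leq\Gamma r^{2+\alpha}$ for $y\in J$, $r>0$.
\end{miniremark}

\begin{lemma}\label{lem:u}
Suppose $n\geq3$.

Then there exist $0<\alpha<1$, a compact set $L\subset\R^n$ with $\Le^n(L)=0$, a
nonzero measure $\sigma$ on $L$ with $\sigma(B_r(y))\leq\Gamma r^{n-1+\alpha}$ for
all balls, and $u\in C^{1,\alpha}(\R^n)$ with the following properties. The
function $u$ is smooth and positive outside $L$ and equals $1$ outside a bounded
set. Moreover, with $d=\dist(\cdot,L)$,
\begin{gather*}
  u+d\,|\nabla u|+d^2|D^2u|\leq\Gamma d^{1+\alpha}\quad\text{outside $L$},\\
  \Delta u=\sigma+h\Le^n\quad\text{for some $h\in L^1(\R^n)$}.
\end{gather*}
\end{lemma}

\begin{proof}
In the notation of \ref{mini:wolff}, let $\rho=\dist(\cdot,J)$. Spread out the
part of $\omega$ lying outside $J$ by defining
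\[
  g(y)=\int_{\R^3\setminus J}\varphi_{\rho(x)/2}(y-x)\ud\omega(x),\qquad
  \tilde\omega=\omega\restrict J+g\Le^3.
\]
Then $\int g\leq1$. Only points $x\in B_{\rho(y)}(y)$ with
$\rho(y)/2\leq\rho(x)\leq2\rho(y)$ contribute to $g(y)$. Hence $g$ is smooth
outside $J$, with $g+\rho|\nabla g|\leq\Gamma\rho^{\alpha-1}$. Also
$\tilde\omega(B_r(y))\leq\omega(B_{2r}(y))$ for $y\in J$.

Let $v=N(\cdot-z)-N*\tilde\omega$. By Newton's theorem $N*\varphi_t\leq N$, with
equality outside $B_t(0)$. Therefore $v\geq G\geq0$ everywhere and $v=G=0$ on $J$.
Away from $z$ there holds $\Delta v=\tilde\omega$. For $y\in J$ and small $r$ it
follows that
\[
  \fint_{\partial B_r(y)}v\ud\Ha^2
  =\frac1{4\pi}\int_0^rt^{-2}\tilde\omega(B_t(y))\ud t\leq\Gamma r^{1+\alpha}.
\]
As $v$ is nonnegative and subharmonic near $J$, this gives
$v\leq\Gamma\rho^{1+\alpha}$ there. Interior estimates for $\Delta v=g$ then give
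$\rho|\nabla v|+\rho^2|D^2v|\leq\Gamma\rho^{1+\alpha}$ on $O\setminus J$, for some
bounded open neighbourhood $O$ of $J$ not containing $z$. In particular $v$ is
locally of class $C^{1,\alpha}$ in $O$.

Let $B$ be the closed unit ball of $\R^{n-3}$, let $L=J\times B$, and regard $v$
as a function on $O\times\R^{n-3}$. Choose a smooth $\chi\geq0$ with compact
support in $O\times B$ and $\chi=1$ near $J\times\{0\}$. Choose a smooth
$\phi\geq0$ whose zero set is $L$ and which equals $1$ outside a bounded set. Then
\[
  u=\chi v+\phi,\qquad\sigma=\chi\,\big((\omega\restrict J)\times\Le^{n-3}\big)
\]
have the required properties.
\end{proof}

\begin{theorem}\label{thm:example}
Suppose $n\geq3$.

Then there exist $0<\alpha<1$, a function $u\geq0$ of class $C^{1,\alpha}$ on
$\R^n$, and a nonzero Radon measure $\sigma$ on $\R^n\times\{0\}$ vanishing on
all sets of dimension less than $n-1+\alpha$, such that the varifolds
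$\mu_\pm=\Ha^n\restrict\graph(\pm u)$ satisfy
\[
  \delta\mu_\pm=-\vec H_\pm\,\mu_\pm\mp e_{n+1}\sigma,
  \qquad \vec H_\pm\in L^1(\mu_\pm),\qquad \sigma\perp\mu_\pm.
\]
In particular, $\mu_+$ has free boundary in $\{x_{n+1}\geq0\}$ with boundary
measure $\sigma$. Moreover, $\mu=\mu_++\mu_-$ has density $1$ almost everywhere,
$\|\delta\mu\|\ll\mu$, and $\partial_\mu\{x_{n+1}>0\}=e_{n+1}\sigma$.
\end{theorem}

\begin{proof}
Take $u$ and $\sigma$ from Lemma \ref{lem:u}, identifying $\R^n$ with
$\R^n\times\{0\}$. For $0<t<1$, testing the equation for $\Delta u$ with
$\max\{t-u,0\}$ gives $\int_{\{u<t\}}|\nabla u|^2\leq\Gamma t$. Since
$u\leq\Gamma d^{1+\alpha}$, it follows that
\begin{equation}\label{eq:energy}
  \int_{\{d\leq r\}}|\nabla u|^2\ud\Le^n\leq\Gamma r^{1+\alpha},
  \qquad\text{hence}\qquad\int|\nabla u|^2d^{-1}\ud\Le^n<\infty.
\end{equation}
Over $\R^n\setminus L$ the graph of $u$ is smooth, and its mean curvature vector
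$\vec H_+$ satisfies
\[
  |\vec H_+|=|\Div A(\nabla u)|\leq|\Delta u|+\Gamma|\nabla u|^2|D^2u|
  \leq|h|+\Gamma|\nabla u|^2d^{-1}.
\]
Thus $\vec H_+\in L^1(\mu_+)$.

Let $W\in C^1_{\mathrm c}(\R^{n+1},\R^{n+1})$ and $X(y)=W(y,u(y))$. Split
$X=(1-\zeta_r)X+\zeta_rX$ in the formula of \ref{mini:graph}. By the divergence
theorem, the contribution of the first summand tends to
$-\int\vec H_+\bullet W\ud\mu_+$ as $r\downarrow0$. Expanding $S$ about $0$, one
finds that the contribution of the second summand is
\[
  \int\nabla u\bullet\nabla(\zeta_rX_{n+1})\ud\Le^n
  +O\Big(r^{-1}\int_{\{d\leq r\}}|\nabla u|^2\ud\Le^n\Big).
\]
By the equation for $\Delta u$ and \eqref{eq:energy}, this tends to
$-\int W_{n+1}\ud\sigma$. The formula for $\delta\mu_+$ follows, and the one for
$\delta\mu_-$ is obtained by reflection.

The two graphs meet exactly in $L\times\{0\}$, which carries $\sigma$ and has
$\Ha^n$ measure $0$. Hence $\sigma\perp\mu_\pm$, the density of $\mu$ is $1$ almost
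everywhere, and $\mu\restrict\{x_{n+1}>0\}=\mu_+$. The singular terms cancel in
$\delta\mu$. The remaining assertions now follow from the definitions.
\end{proof}

\begin{remark}
Both $\mu_+$ and $\mu_-$ have density $1$ on $L\times\{0\}$, but their first
variations are opposite there. Thus Theorem \ref{thm:local} and both parts of
Corollary \ref{cor:boundaries} have no analogue for $n\geq3$. In accordance with
Theorem \ref{thm:perp}, the direction of $\partial_\mu\{x_{n+1}>0\}$ is normal to
the varifold, whereas a classical conormal is tangent to it.
\end{remark}

\begin{remark}
Since $u=1$ outside a bounded set, the graph of $u$ can be closed up smoothly
within $\{x_{n+1}\geq1\}$. The resulting compact hypersurface lies in a compact
smooth domain whose boundary is flat near $L\times\{0\}$. The example therefore
also applies to the compact domains considered in \cite{DM21}.
\end{remark}

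\begin{thebibliography}{HKM93}

\bibitem[All72]{All72}
W.~K. Allard.
On the first variation of a varifold.
\emph{Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem[Bou87]{Bou87}
J.~Bourgain.
On the Hausdorff dimension of harmonic measure in higher dimension.
\emph{Invent. Math.}, 87:477--483, 1987.

\bibitem[Bra78]{Bra78}
K.~A. Brakke.
\emph{The motion of a surface by its mean curvature}.
Mathematical Notes 20, Princeton University Press, 1978.

\bibitem[CET94]{CET94}
P.~Constantin, W.~E, and E.~S. Titi.
Onsager's conjecture on the energy conservation for solutions of Euler's equation.
\emph{Comm. Math. Phys.}, 165:207--209, 1994.

\bibitem[Che55]{Che55}
S.-S. Chern.
An elementary proof of the existence of isothermal parameters on a surface.
\emph{Proc. Amer. Math. Soc.}, 6:771--782, 1955.

\bibitem[DM21]{DM21}
L.~De~Masi.
Rectifiability of the free boundary for varifolds.
\emph{Indiana Univ. Math. J.}, 70:2603--2651, 2021.

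\bibitem[HKM93]{HKM93}
J.~Heinonen, T.~Kilpel\"ainen, and O.~Martio.
\emph{Nonlinear potential theory of degenerate elliptic equations}.
Oxford University Press, 1993.

\bibitem[JW88]{JW88}
P.~W. Jones and T.~H. Wolff.
Hausdorff dimension of harmonic measures in the plane.
\emph{Acta Math.}, 161:131--144, 1988.

\bibitem[KS26]{KS26}
S.~Kolasi\'nski and M.~Santilli.
Perpendicularity and locality for codimension-one varifolds with bounded
anisotropic mean curvature.
arXiv:2603.21983, 2026.

\bibitem[LM09]{LM09}
G.~P. Leonardi and S.~Masnou.
Locality of the mean curvature of rectifiable varifolds.
\emph{Adv. Calc. Var.}, 2:17--42, 2009.

\bibitem[LVV05]{LVV05}
J.~L. Lewis, G.~C. Verchota, and A.~L. Vogel.
Wolff snowflakes.
\emph{Pacific J. Math.}, 218:139--166, 2005.

\bibitem[Men09]{Men09}
U.~Menne.
Some applications of the isoperimetric inequality for integral varifolds.
\emph{Adv. Calc. Var.}, 2:247--269, 2009.

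\bibitem[Men10]{Men10}
U.~Menne.
A Sobolev Poincar\'e type inequality for integral varifolds.
\emph{Calc. Var. Partial Differential Equations}, 38:369--408, 2010.
Cited with the numbering of the arXiv preprint, where 2.18 is the lemma
``Approximation by $Q$ valued functions''.

\bibitem[Men13]{Men13}
U.~Menne.
Second order rectifiability of integral varifolds of locally bounded first
variation.
\emph{J. Geom. Anal.}, 23:709--763, 2013.

\bibitem[Men16]{Men16}
U.~Menne.
Weakly differentiable functions on varifolds.
\emph{Indiana Univ. Math. J.}, 65:977--1088, 2016.

\bibitem[MS22]{MS22}
U.~Menne and C.~Scharrer.
A priori bounds for geodesic diameter. Part II. Fine connectedness properties of
varifolds.
arXiv:2209.05955, 2022.

\bibitem[Sch09]{Sch09}
R.~Sch\"atzle.
Lower semicontinuity of the Willmore functional for currents.
\emph{J. Differential Geom.}, 81:437--456, 2009.

\bibitem[Sim83]{Sim83}
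L.~Simon.
\emph{Lectures on geometric measure theory}.
Centre for Mathematical Analysis, Australian National University, 1983.

\bibitem[Tar85]{Tar85}
L.~Tartar.
Estimations fines des coefficients homog\'en\'eis\'es.
In \emph{Ennio De Giorgi colloquium}, pages 168--187. Pitman, 1985.

\bibitem[Wol95]{Wol95}
T.~H. Wolff.
Counterexamples with harmonic gradients in $\R^3$.
In \emph{Essays on Fourier analysis in honor of Elias M. Stein}, pages 321--384.
Princeton University Press, 1995.

\end{thebibliography}

\end{document}
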